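\documentclass{article}
\usepackage{amsmath,amssymb}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\def\ord{\mathop{\rm ord}\nolimits}
\def\ini{\mathop{\rm in}}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}
\newenvironment{proof}[1][Proof]{\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}

\begin{document}

\title{Moh's Theorem for Planes in Space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $f=0$ be a surface in $\bC^3$ isomorphic to $\bC^2$. The Abhyankar--Sathaye
conjecture predicts that $f$ is a coordinate. We prove this whenever some plane
section of the surface has one branch at infinity. The degree of $f$ is arbitrary,
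and so are the genus, the singularities and the multiplicity of the section.
The main step shows that the critical values of $f$ on the parallel planes tend to
infinity. It gives a three-dimensional counterpart of Moh's theorem on pencils of
curves with one branch at infinity.
\end{abstract}

\section{Main result}
We say that $f\in\bC[u,y,z]$ \textit{defines a plane} if
$\bC[u,y,z]/(f)\cong\bC[a,b]$. We call $f$ a \textit{coordinate} if it is a component
of a polynomial automorphism of $\bC^3$. According to the Abhyankar--Sathaye
conjecture, every polynomial which defines a plane is a coordinate. Russell and
Sathaye \cite{RS} proved this when the section of the plane by $u=0$ is isomorphic to
the affine line. We show that only the number of branches at infinity of the section
matters.

\begin{Theorem}\label{Th:main}
Let $f\in\bC[u,y,z]$ define a plane. If the curve $f(0,y,z)=0$ has one branch at
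infinity, counted without multiplicity, then $f$ is a coordinate.
\end{Theorem}

Conversely, every coordinate satisfies this hypothesis after an automorphism of
$\bC^3$. Thus the theorem characterizes rectifiable planes. It does not settle the
conjecture, because we cannot show that every plane has such a section.

The hypothesis can often be checked at a single point at infinity.

\begin{Corollary}
Let $f$ define a plane with closure $\bar H\subset\bP^3$. Suppose that some line at
infinity meets $\bar H$ in only one point, and that $\bar H$ is smooth there. Then
$f$ is a coordinate. In particular this holds if $f=y^d+f_{d-1}+\dots+f_0$, where
$f_i$ is a form of degree $i$ and $y$ does not divide $f_{d-1}$.
\end{Corollary}

\begin{proof}
A general plane through the line cuts $\bar H$ along a curve with one point at
infinity, and this curve is smooth at that point. For the last statement choose a
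point at infinity where $y=0$ and $f_{d-1}\neq0$, and a general line at infinity
through it.
\end{proof}

\begin{Example}\label{Ex:1}
The polynomial $f=(y^2-u)^2-z^3-y$ defines the plane
$$ z=a,\qquad y=b^2-a^3,\qquad u=(b^2-a^3)^2-b .$$
The section $u=0$ has genus $3$. It is embedded in the $(y,z)$-plane as the quartic
$y^4-z^3=y$, and in the $(a,b)$-plane as the sextic $(b^2-a^3)^2=b$. The
characteristic sequences of these embeddings are $(3,4)$ and $(4,6,3)$.
\end{Example}

This example shows the difficulty. The section lies in two planes, and the two
embeddings need not be equivalent. We have to move the curve inside one of the planes
without destroying the other.

\section{Critical values at infinity}
Moh's theorem \cite{Moh}, \cite{Ephraim} says that if one fibre of a polynomial in
two variables has one branch at infinity, then the polynomial has no critical values
at infinity. Gwo\'zdziewicz \cite{Gw} extended it to a bound in terms of the number
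of branches of one fibre. Theorem~\ref{Th:main} gives the following statement of
the same kind in space.

\begin{Corollary}
If one fibre of $f:\bC^3\to\bC$ is a plane with a plane section having one branch at
infinity, then $f$ has no critical points and no bifurcation values, and all its
fibres are planes.
\end{Corollary}

By Moh's theorem, nothing happens at infinity inside the planes $u=c$. The remaining
danger is a critical point of $f(c,y,z)$ whose critical value stays bounded as
$c\to\infty$. The next theorem excludes it, and it is the core of the paper.

\begin{Theorem}\label{Th:Crit}
Let $f$ define a plane, and let the curve $f(0,y,z)=0$ be reduced with one branch at
infinity. Then all critical values of the polynomial $f(c,y,z)$ tend to infinity as
$c\to\infty$.
\end{Theorem}

\begin{Example}\label{Ex:2}
On the smooth contractible threefold $u+u^2f+y^2+z^3=0$ (the Russell cubic, see
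\cite{ML}) the surface $f=0$ is a plane. Its section by $u=0$ is a cuspidal cubic,
and all surfaces $u=c\neq0$ are planes. The critical value of $f$ on $u=c$ is
$-1/c$, which tends to $0$. The surfaces $f=t\neq0$ have second Betti number~$2$.
\end{Example}

So both theorems fail if $\bC^3$ is replaced by a contractible threefold, even when
only one fibre of $u$ is not a plane.

\medskip
\textbf{Question.} Does Theorem~\ref{Th:main} remain true for sections with two
branches at infinity?

\section{Proofs}
We describe each of the two embeddings of the section by a tower of approximate
roots. Then we follow a hypothetical critical point through a nested sequence of
non-archimedean polydiscs, and compare the two towers in each of them.

\subsection{Notation}
Let $\Delta=(\delta_0,\dots,\delta_r)$, $r\geq1$, be positive integers with greatest
common divisor~$1$. Put
$$ d_i=\gcd(\delta_0,\dots,\delta_i),\quad n_i=d_{i-1}/d_i,\quad w_i=n_i\delta_i,\quad
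\Gamma_i=\delta_0\bN+\dots+\delta_i\bN,\quad\Gamma=\Gamma_r .$$
We call $\Delta$ \textit{free} if $n_i\geq2$ and $w_i\in\Gamma_{i-1}$ for
$1\leq i\leq r$, and $n_0:=w_1/\delta_0\geq2$.

Let $\Delta$ be free, and give the variable $g_i$ the weight $\delta_i$. A monomial
$g_0^{a_0}\cdots g_r^{a_r}$ is \textit{standard} if $a_i<n_i$ for all $i\geq1$.
Every element of $\Gamma$ is the weight of exactly one standard monomial, and
$\Gamma\cap d_i\bZ=\Gamma_i$. Since $n_0,n_1\geq2$, we have
\begin{equation}\label{Eq:d1}
d_1\notin\Gamma,\quad\mbox{so no $\Gamma_i$ with $i\geq1$ is generated by one element.}
\end{equation}
Let $m_i$ be the standard monomial of weight $w_i$. It involves only
$g_0,\dots,g_{i-1}$, and $m_1=g_0^{n_0}$. The binomials $B_i=g_i^{n_i}-m_i$,
$1\leq i\leq r$, generate the ideal of the monomial curve $g_i=x^{\delta_i}$. We
denote the ring of this curve over a field $\Bbbk$ by $\Bbbk[x^\Gamma]$. All fields
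have characteristic zero.

A \textit{$\Gamma$-algebra} is a $\Bbbk$-algebra with a degree function and an
isomorphism of the associated graded algebra with $\Bbbk[x^\Gamma]$. We write
$cx^\nu+\cdots$ for an element whose part of degree $\nu$ is $cx^\nu$ and whose
other terms have lower degree.

\subsection{Normal systems}
\begin{Definition}
A system of type $\Delta$ in a $\Gamma$-algebra $R$ consists of elements
$\gamma_i=x^{\delta_i}+\cdots$ of $R$, $0\leq i\leq r$, and polynomials
$$E_i=B_i+(\mbox{terms of lower weight in }g_0,\dots,g_i)-\beta_ig_{i+1},
\qquad 1\leq i\leq r,$$
with $E_i(\gamma)=0$. The last term is allowed only if $i<r$ and $\delta_{i+1}<w_i$.

A monomial is forbidden for $E_i$ if it is divisible by $g_i^{n_i-1}$, or if $i=1$
and it is divisible by $g_0^{n_0-1}$. The system is normal if every $E_i-B_i$
consists of standard monomials which are not forbidden.
\end{Definition}

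The standard monomials in $\gamma$ form a basis of $R$, so $R=\Bbbk[g]/(E)$. A term
of $E_i$ of weight $w_i-k$ is said to have \textit{gap} $k$. We use two
\textit{operations of gap $k\geq1$}, in which $c$ is a constant and $M$ a monomial.
\begin{description}
\item[(a)] Substitute $g_j+cM$ for $g_j$ in the equations, and change $\gamma_j$
accordingly. Here $M$ has weight $\delta_j-k$ and involves only $g_0,\dots,g_{j-1}$
(only $g_1$ if $j=0$).
\item[(b)] Add $cME_j$ to $E_i$, where $j<i$. Here $M$ has weight $w_i-w_j-k$ and
involves only $g_0,\dots,g_i$.
\end{description}

\begin{Lemma}\label{L:normal}
Every system can be made normal by operations whose gaps lie in the group generated
by the gaps of its terms. A $\Gamma$-algebra has at most one normal system of a given
type.
\end{Lemma}

\begin{proof}
Treat the gaps $k=1,2,\dots$ in turn, and for each $k$ the indices $i=1,\dots,r$ in
turn. Operations (b) turn the terms of $E_i$ of gap $k$ into a multiple of one
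standard monomial. If this monomial is forbidden, an operation (a) removes it. The
parts already treated do not change. This proves the first statement.

Let $(\gamma,E)$ and $(\gamma',E')$ be normal. If $\gamma=\gamma'$ then $E=E'$.
Otherwise there is $k\geq1$ such that
$\gamma_i'-\gamma_i=c_ix^{\delta_i-k}+\cdots$ for all $i$, with some $c_i\neq0$.
Note that $c_i\neq0$ implies $\delta_i-k\in\Gamma$. Write $m_i=\prod_j g_j^{a_{ij}}$
and $\ell_i=n_ic_i-\sum_j a_{ij}c_j$. Then
$$(E_i-E_i')(\gamma')=E_i(\gamma')-E_i(\gamma)=\ell_ix^{w_i-k}+\cdots .$$
Hence
\begin{itemize}
\item[$(*)$] if $\ell_i\neq0$, then the standard monomial of weight $w_i-k$ is either
$g_{i+1}$ or a monomial in $g_0,\dots,g_i$ which is not forbidden.
\end{itemize}

Let $j$ be the least index with $d_j\mid k$. We claim that if $j\geq2$, then $c_i=0$
for all $i<j$. Choose $0<q<n_j$ such that $k'=k+q\delta_j\in d_{j-1}\bZ$. If $i<j$
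and $c_i\neq0$, then the standard monomial of weight $\delta_i-k$ contains $g_j^q$,
and so
\begin{equation}\label{Eq:k}
\delta_i-k'\in\Gamma_{j-1}.
\end{equation}
By $(*)$ we have $\ell_i=0$ for $1\leq i<j$, except possibly when $i=j-1$ and
$k=w_{j-1}-\delta_j$. Outside this exceptional case, $(c_0,\dots,c_{j-1})$ is
proportional to $(\delta_0,\dots,\delta_{j-1})$. If it is not zero, then
(\ref{Eq:k}) holds for all $i<j$. This gives $\Gamma_{j-1}=k'\bN$, contrary to
(\ref{Eq:d1}). In the exceptional case $k'=w_{j-1}$, so (\ref{Eq:k}) gives
$c_{j-1}=0$, and also $c_0=0$ if $j=2$. If $j\geq3$, then $k'\in d_{j-2}\bZ$ and the
previous argument applies to $(c_0,\dots,c_{j-2})$ and $\Gamma_{j-2}$. The claim
follows.

Let $i$ be the least index with $c_i\neq0$. If $i\geq2$, then $d_i\mid k$, so
$\delta_i-k$ is the weight of a standard monomial $M$ in $g_0,\dots,g_{i-1}$. Now
$\ell_i=n_ic_i\neq0$, and $g_i^{n_i-1}M$ contradicts $(*)$.

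If $i\leq1$, then $d_1\mid k$. So $c_0\neq0$ implies $\delta_0-k\in\delta_1\bN$, and
$c_1\neq0$ implies $\delta_1-k\in\delta_0\bN$. These two relations cannot both hold,
because neither of $\delta_0,\delta_1$ divides the other. Thus $\ell_1\neq0$. The
standard monomial of weight $w_1-k$ is divisible by $g_0^{n_0-1}$ or by
$g_1^{n_1-1}$, which again contradicts $(*)$.
\end{proof}

\subsection{Families of curves with one place at infinity}
A \textit{one-place curve} is a geometrically integral affine curve with one
geometric place at infinity. Its \textit{semigroup} consists of the orders of poles
of its regular functions at this place. We recall the structure theorem of Abhyankar
and Moh \cite{AM1}, \cite{AM2}; see \cite{SS} or \cite{Suzuki} for this form.

\begin{Theorem}\label{Th:AM}
Let $\varphi\in\Bbbk[y,z]$ define a one-place curve with semigroup $\Gamma$. If
$\Gamma=\bN$, then $\varphi$ is a coordinate. Otherwise there are a free sequence
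$\Delta$ generating $\Gamma$, with $\delta_{i+1}<w_i$ for $1\leq i<r$, and
polynomials $g_0,\dots,g_r$, $g_{r+1}=\varphi$, such that
$\Bbbk[g_0,g_1]=\Bbbk[y,z]$ and
\begin{equation}\label{Eq:tower}
P_i(g_0,\dots,g_i)=\beta_ig_{i+1},\qquad 1\leq i\leq r .
\end{equation}
Here $\beta_i\in\Bbbk^*$, and $P_i$ is the sum of $B_i$ and terms of lower weight.
\end{Theorem}

We call (\ref{Eq:tower}) a \textit{tower} of $\varphi$. The standard monomials form
a basis of $\Bbbk[y,z]$ over $\Bbbk[\varphi]$. For $\lambda$ in any extension of
$\Bbbk$, the curve $\varphi=\lambda$ is a one-place curve. Its ring is a
$\Gamma$-algebra, and the tower gives a system in it. By Lemma~\ref{L:normal} we may
assume that these systems are normal.

Put $\delta_{r+1}=0$. \textit{Rescaling by $\rho$} replaces $g_i$ by
$\rho^{\delta_i}g_i$. It multiplies $\beta_i$ by $\rho^{w_i-\delta_{i+1}}$.

The next theorem is the only place where we use that \textit{every} fibre of $u$ is
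a plane. In Example~\ref{Ex:2} we have $\beta_1=-u^2$.

\begin{Theorem}\label{Th:const}
Let $\varphi\in\bC[u,y,z]$. Suppose that $\varphi$ over $\bC(u)$, and all
$\varphi(c,y,z)$ with $c\in\bC$, define one-place curves with the same semigroup
$\Gamma\neq\bN$. Then $\varphi$ has a tower over $\bC(u)$ such that
$\bC[u,g_0,g_1]=\bC[u,y,z]$, all $P_i$ have coefficients in $\bC[u]$, and all
$\beta_i$ lie in $\bC^*$.
\end{Theorem}

\begin{proof}
Take a normal tower over $\bC(u)$. Fix $c$ and put $\pi=u-c$,
$\cO=\bC(\varphi)[[\pi]]$ and $A=\bC[u,y,z]\otimes_{\bC[u,\varphi]}\cO$. The ring
$A$ is a noetherian domain. By Theorem~\ref{Th:AM}, both $A[1/\pi]$ and
$\bar A=A/\pi A$ are $\Gamma$-algebras. In both, the degree of a non-constant
element $\xi$ is the degree of the function field over the subfield generated by
$\xi$ and the constants. The residue degree of a valuation is at most the degree of
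the extension. Hence $\deg\bar\xi\leq\deg\xi$ for $\xi\in A$.

The $\cO$-module $\{\xi\in A:\deg\xi\leq\nu\}$ has finite rank and is
$\pi$-adically separated, so it is free. Its reduction embeds in the part of
$\bar A$ of degree at most $\nu$, and the dimensions agree. Therefore $A$ has an
$\cO$-basis $e_\nu$, $\nu\in\Gamma$, with $\deg e_\nu=\deg\bar e_\nu=\nu$. The
coefficient of $e_{\nu+\nu'}$ in $e_\nu e_{\nu'}$ is a unit. So the leading
coefficient of $e_\nu$ has order $\kappa_c\nu$ for some integer $\kappa_c$. After
rescaling by $\pi^{\kappa_c}$ we may assume that $e_\nu=x^\nu+\cdots$.

Write $g_i=\sum_\nu a_{i\nu}e_\nu$. Let $\theta\geq0$ be the least rational number
with $\ord_\pi a_{i\nu}\geq-\theta(\delta_i-\nu)$ for all $i$ and $\nu$. Adjoin
$\pi^\theta$ to $\cO$. The elements $\pi^{\theta\nu}e_\nu$ span a ring which
contains all $\pi^{\theta\delta_i}g_i$. The standard monomials in the latter form
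another basis of this ring, so the equations of the system rescaled by $\pi^\theta$
have integral coefficients. If $\theta>0$, the ring reduces to the monomial algebra.
The system then reduces to a normal system different from $(x^{\delta_i},B_i)$,
contrary to Lemma~\ref{L:normal}.

Thus $\theta=0$. The polynomials $g_i$, the coefficients of $P_i$ and the $\beta_i$
have no pole at $u=c$. For $\beta_r$ this holds because the constant term
$P_r(0)-\beta_r\varphi$ of the last equation lies in $\cO$.

Suppose that some $\beta_j$ vanishes at $c$, and take the least such $j$. By
(\ref{Eq:tower}), the reductions $\bar g_0,\bar g_1\in\bC[y,z]$ are algebraically
dependent. Hence both are polynomials in a single polynomial
\cite[Section~1.2]{Schinzel}. The degree of that polynomial in $\bar A$ lies in
$\Gamma$ and divides $d_1$, contrary to (\ref{Eq:d1}). So all $\beta_j$ are units at
$c$. It follows that $\bar g_0,\bar g_1$ generate the field $\bC(y,z)$, and so they
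are algebraically independent.

For the original tower we have shown that $\ord_\pi\beta_r=-\kappa_cw_r$. Thus
$\kappa_c=0$ for almost all $c$. Rescale by $\prod_c(u-c)^{\kappa_c}$. Now
$g_i\in\bC[u,y,z]$, $P_i$ has polynomial coefficients, and $\beta_i\in\bC^*$. Every
element of $\bC[u,y,z]$ lies in $\bC(u)[g_0,g_1]$. Its coefficients have no poles,
because $g_0,g_1$ are algebraically independent on every plane $u=c$.
\end{proof}

\subsection{The limit curve}
Let $\Gamma'$ be a numerical semigroup, let $\delta\in\Gamma'$, and let $n\geq2$ be
prime to $\delta$. Put $\omega=n\delta$ and $\Gamma=n\Gamma'+\delta\bN$. We consider
the $\Gamma$-algebra
\begin{equation}\label{Eq:R}
R=\bC[x^{n\Gamma'}][t]\subset\bC((1/x)),\qquad
t=x^\delta(1+x^{-\omega})^{1/n},\qquad t^n=x^\omega+1 .
\end{equation}

\begin{Lemma}\label{L:limit}
Let $(\gamma,E)$ be a normal system of type $\Delta$ in $R$ with all $\beta_i=0$.
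Put $I=\{i:n\nmid\delta_i\}$ and $e=\min I$.
\begin{description}
\item[(i)] For $i\in I$ we have $\delta_i=q_i\delta$ and $\gamma_i=t^{q_i}$, where
$q_i\in\bN$. Moreover $\sigma=n/q_e$ is an integer. For $i\notin I$ we have
$\gamma_i=x^{\delta_i}$.
\item[(ii)] For $i\in I\setminus\{e\}$ we have $E_i=B_i=g_i^{n_i}-g_{i'}$, where
$i'\in I$ and $i'<i$.
\item[(iii)] The weight of a standard monomial is divisible by $n$ if and only if
the variables $g_i$, $i\in I$, occur in it only through $g_e^\sigma$.
\item[(iv)] Every $B_i$ not listed in (ii) contains these variables only through
$g_e^\sigma$, and $E_i$ is obtained from $B_i$ by replacing $g_e^\sigma$ with
$g_e^\sigma-1$.
\end{description}
\end{Lemma}

\begin{proof}
The least element of $\Gamma$ not divisible by $n$ is $\delta$, so
$\delta=\delta_{i_0}$ for some $i_0$. For any other $i\in I$, the number $\delta_i$
is the sum of $\delta$ and a non-zero element of $\Gamma$. Then $g_i$ is the linear
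part of an element of the ideal $(B)$. So $g_i=m_j$ for some $j>i$, and $j\in I$.
Different indices $i$ give different $j$. It follows that
$$I=\{i_0>i_1>\dots>i_p=e\},\qquad m_{i_l}=g_{i_{l+1}},\qquad
\delta_{i_l}=q_{i_l}\delta,\qquad q_{i_l}=n_{i_0}\cdots n_{i_{l-1}} .$$

We prove that $q_e\mid n$. We may assume $p\geq1$. Put $j=i_{p-1}$ and $d=d_{j-1}$.
Since $m_1$ is not linear, $j\geq2$. For $l<p$ the number $d$ is divisible by
$d_{i_l-1}$, and $\delta_{i_l}$ has order $n_{i_l}$ modulo $d_{i_l-1}$. Applying this
for $l=0,\dots,p-1$ in turn gives two facts:
\begin{equation}\label{Eq:two}
d\mid N\delta\ \Rightarrow\ q_e\mid N;\qquad\qquad
\nu\in\Gamma_{j-1},\ \nu-\delta\in\Gamma\ \Rightarrow\ \nu-\delta_e\in\Gamma_{j-1}.
\end{equation}
For the second, note that if $\nu-\delta_{i_l}\in\Gamma$, then the standard monomial
of this weight contains $g_{i_l}^{n_{i_l}-1}$. So $\nu-\delta_{i_{l+1}}\in\Gamma$.

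The $\omega$-th roots of unity act on $R$ by multiplying $x$. By uniqueness of the
normal system, $\gamma_i\in x^{\delta_i}\bC[[x^{-\omega}]]$ for all $i$. By
(\ref{Eq:d1}) there is $i<j$, $i\neq e$, such that $\delta_i$ is a minimal generator
of $\Gamma_{j-1}$. Then $i\notin I$, so $x^{\delta_i}\in R$. If
$\gamma_i\neq x^{\delta_i}$, then the degree of the difference is
$\delta_i-N\omega\in\Gamma$ with $N\geq1$. Hence $\delta_i-\delta\in\Gamma$, and
(\ref{Eq:two}) contradicts the minimality of $\delta_i$. So
$\gamma_i=x^{\delta_i}$.

As $\beta_{j-1}=0$, the ring $\bC[\gamma_0,\dots,\gamma_{j-1}]$ is spanned by the
standard monomials in these elements. The completion of its fraction field therefore
has value group $d\bZ$. It contains $x^{\delta_i}$, hence also $x^d$ by Hensel's
lemma. So it equals $\bC((x^{-d}))$, and $\gamma_e\in\bC((x^{-d}))$.

All exponents of $x$ in $\gamma_e$ are congruent to $\delta_e$ modulo $n$. Thus
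$\gamma_e=t^qG(x)$ with $0<q<n$ and $G$ a non-zero polynomial. Then
$\gamma_e^n=(x^\omega+1)^qG^n$ is a polynomial in $x^d$. Its roots of multiplicity
not divisible by $n$ are exactly the roots of $x^\omega+1$. Hence $d\mid\omega$, and
(\ref{Eq:two}) gives $q_e\mid n$.

The variables $g_i$, $i\in I$, contribute $\delta\sum_l a_{i_l}q_{i_l}$ to the
weight of a standard monomial, where $a_{i_l}<n_{i_l}$ for $l<p$. As $q_e\mid n$,
this proves (iii). If $i\notin I$ or $i=e\geq1$, then $n\mid w_i$, so $B_i$ has the
form stated in (iv). Since $t^n-1=x^\omega$, the formulas in (i), (ii) and (iv)
define a system in $R$. It is normal because $\sigma\geq2$. By Lemma~\ref{L:normal}
it equals $(\gamma,E)$.
\end{proof}

\subsection{Polydiscs}
Fix a polynomial $V\in\bC[a,b]$ defining a one-place curve with semigroup different
from $\bN$. Fix a tower of $V$ and write it as
$$S_i(h_0,\dots,h_i)=\alpha_ih_{i+1},\qquad 1\leq i\leq L,\qquad h_{L+1}=V .$$
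\textit{At level $l$} we use only $h_0,\dots,h_l$, and we divide their weights by
their greatest common divisor. These weights generate a semigroup $\Gamma^{(l)}$.
Let $\delta$ be the weight of $h_l$, let $n$ be the degree of $S_l$ in $h_l$, and
let $\omega=n\delta$. Then $\Gamma^{(l)}=n\Gamma^{(l-1)}+\delta\bN$ and
$\Gamma^{(0)}=\bN$. We now write $e_\nu$ for the standard monomial in $h$ of
weight~$\nu$.

Let $K=\bC((1/v))$, with an absolute value which is trivial on $\bC$ and satisfies
$|v|>1$. For $T>1$, the \textit{polydisc $T$} is the closed polydisc on which a
variable of weight $\nu$ has radius $T^\nu$. We write $\|\cdot\|_T$ for the Gauss
norm of series convergent on it. A series of norm at most $T^\nu$ has an
\textit{initial form} in weight $\nu$, which is a complex polynomial: keep the terms
of norm exactly $T^\nu$, and replace each coefficient by its leading coefficient.

Let $\psi(h_0,\dots,h_l)$ be a series with $\|\psi\|_T<|v|\leq T^\omega$. Put
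$$F_i=S_i-\alpha_ih_{i+1}\quad(i<l),\qquad F_l=S_l-v-\psi,\qquad T_*=|v|^{1/\omega}.$$
Let $\cA_T$ be the quotient by $(F_1,\dots,F_l)$ of the ring of series convergent on
the polydisc $T$. The initial forms of the $F_i$ are the binomials of the tower,
except that $1$ is subtracted from the last one when $T=T_*$. They form a regular
sequence, so they generate the initial ideal. Consequently every element of $\cA_T$
has a unique expansion $\sum a_\nu e_\nu$, and its norm is $\max|a_\nu|T^\nu$.
Initial forms of elements of $\cA_T$ lie in the monomial algebra of $\Gamma^{(l)}$
if $T>T_*$. If $T=T_*$, they lie in the algebra (\ref{Eq:R}) with
$\Gamma'=\Gamma^{(l-1)}$ and $t=h_l$.

\begin{Definition}
A configuration of level $l\geq1$ consists of $K$, $\psi$ and $T>T_*$ as above, a
free sequence $\Delta$ generating $\Gamma^{(l)}$, and the following data on the
polydisc $T$ in the variables $g_0,\dots,g_{r+1}$, where $g_{r+1}$ has weight $0$.
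\begin{description}
\item[(C1)] Series $E_i(g_0,\dots,g_{i+1})$, $1\leq i\leq r$, with
$\|E_i-B_i\|_T<T^{w_i}$ and $\|\partial E_i/\partial g_{i+1}\|_T\leq1$.
\item[(C2)] Elements $\gamma_0,\dots,\gamma_r\in\cA_T$ with
$\|\gamma_i-e_{\delta_i}\|_T<T^{\delta_i}$ and $E_i(\gamma,0)=0$.
\item[(C3)] A $\bar K$-point $Z$ of the polydisc at which all $E_i$ vanish and the
matrix $(\partial E_i/\partial g_j)_{j\leq r}$ has rank less than $r$.
\end{description}
\end{Definition}

The variable $g_{r+1}$ stands for the value of $f$. Condition (C2) says that the
curve $g_{r+1}=0$ comes from the pencil of $V$. Condition (C3) says that a curve on
which $g_{r+1}$ is a constant of absolute value at most $1$ is singular.

\begin{Theorem}\label{Th:no}
There are no configurations.
\end{Theorem}

\begin{proof}
Take a configuration of the least possible level $l$.

\medskip
\textit{Step 1. Shrinking to $T_*$.}
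Let $T'$ be the least number in $[T_*,T]$ such that
$\|\gamma_i\|_{T'}\leq T'^{\,\delta_i}$ and $\|E_i\|_{T'}\leq T'^{\,w_i}$ for all $i$.
The terms of $E_i-B_i$ of weight at least $w_i$ have norm less than $T'^{\,w_i}$. The
same holds for the terms of lower weight which contain $g_{i+1}$, because their
coefficients have absolute value at most $1$ by (C1), and $T'>1$. Only finitely many
other terms occur. The analogous statements hold for $\gamma_i-e_{\delta_i}$. Hence
$T'<T$, and the initial forms $(\ini\gamma,\ini E)$ at $T'$ make up a system of type
$\Delta$ with all $\beta_i=0$.

The point $Z$ lies in the polydisc $T'$. Otherwise let $T''\in(T',T]$ be the least
radius of a polydisc containing it. At $T''$ we have $\ini E_i=B_i$. So $Z$ reduces
to a singular point of the monomial curve other than the origin, which is
impossible.

Every gap $k$ occurring in $\ini E$ satisfies $T'^{\,k}=|v|^N$ for an integer $N$.
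An operation of such a gap with coefficient $c$ lifts to an operation on
$(\gamma,E,Z)$ with coefficient $cv^N$. The lifted operations preserve the polydisc
$T'$ and condition (C3). They also preserve the dependence of $E_i$ on
$g_0,\dots,g_{i+1}$ only, and the bound on $\partial E_i/\partial g_{i+1}$. By
Lemma~\ref{L:normal} we may thus assume that $(\ini\gamma,\ini E)$ is normal.

If $T'>T_*$, this is a normal system in the monomial algebra, so it equals
$(x^{\delta_i},B_i)$. We get a configuration with $T'$ in place of $T$, and we
repeat the step. Each such $T'$ satisfies $T'^{\,k}\in|v|^{\bZ}$ for some
$1\leq k\leq\max w_i$. Only finitely many numbers in $[T_*,T]$ have this property.
So we reach $T'=T_*$ with a normal system in the algebra $R$ of (\ref{Eq:R}).

\medskip
\textit{Step 2. Locating $Z$.}
Choose $\rho\in\bar K$ with $\rho^\omega=v$. The reductions of
$Z_i/\rho^{\delta_i}$ give a singular point of the curve with ring $R$. The curve
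$t^n=\tau^\delta+1$ is smooth. Putting $\tau=x^n$, we see that there is no singular
point if $l=1$. So $l\geq2$, and at the singular point $t^n=1$ and $x^\nu=0$ for all
non-zero $\nu\in n\Gamma'$. Changing $\rho$, we may assume that $t=1$ there. Put
$t_0=\rho^\delta$, so that $t_0^n=v$. In the notation of Lemma~\ref{L:limit},
$$|Z_i-t_0^{q_i}|<T_*^{\delta_i}\quad(i\in I),\qquad
  |Z_i|<T_*^{\delta_i}\quad(i\notin I).$$
From now on we work over $K(t_0)=\bC((1/t_0))$, and we take $T_1<T_*$ close enough
to $T_*$.

\medskip
\textit{Step 3. Passing to level $l-1$.}
By Hensel's lemma, on the polydisc $T_1$ in $h_0,\dots,h_{l-1}$ the equation $F_l=0$
has a solution $h_l=t_0+\psi'$ with $\|\psi'\|_{T_1}<|t_0|$. Then $F_{l-1}$ becomes
$S_{l-1}-\alpha_{l-1}t_0-\alpha_{l-1}\psi'$. The weight $\delta$ of $h_l$ is less
than the weight $\omega'$ of $S_{l-1}$, so $|t_0|=T_*^\delta<T_1^{\omega'}$. Thus we
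have the data of level $l-1$, with $\alpha_{l-1}t_0$ in place of $v$. We map the
$\gamma_i$ to the new algebra.

Next we transform the equations $E_i$. In the position of $g_e$ we introduce the
variable $s=g_e^\sigma-v$ of weight $\omega$, by substituting
$$g_e=t_0^{q_e}(1+s/v)^{1/\sigma}.$$
We restrict $s$ and the $g_i$ with $i\notin I$ to the polydisc $T_1$. Note that
$\|\partial g_e/\partial s\|=T_*^{\delta_e-\omega}\leq1$, so the bound in (C1) is
kept.

Now take the indices $i\in I\setminus\{e\}$ in increasing order. By
Lemma~\ref{L:limit}(ii), the series $E_i$ differs from $g_i^{n_i}-t_0^{n_iq_i}$ by a
series of norm less than $T_*^{w_i}$. By Hensel's lemma, $E_i=0$ has a unique
solution $g_i=\chi$ with $\|\chi-t_0^{q_i}\|<T_*^{\delta_i}$. We substitute it and
discard $E_i$.

Such an \textit{elimination} preserves the shape of (C1). Indeed, $\chi$ depends only
on the earlier variables and on $g_{i+1}$, and
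$$\|\partial\chi/\partial g_{i+1}\|\leq
T_*^{\delta_i-w_i}\,\|\partial E_i/\partial g_{i+1}\|\leq1 .$$
In the preceding equation, if there is one, the last variable is now $g_{i+1}$, and
the derivative with respect to it has norm at most $1$. The later equations keep
their last variables and the corresponding derivatives. The elimination lowers both
the number of equations and the rank in (C3) by one. By uniqueness, $Z$ and
$(\gamma,0)$ satisfy $g_i=\chi$, so they solve the remaining equations.

By Lemma~\ref{L:limit}(iv), each remaining $E_i$ differs from the binomial $B_i$,
with $g_e^\sigma$ replaced by $s$, by a series of norm less than $T_*^{w_i}$. This
norm is less than $T_1^{w_i}$ for $T_1$ close to $T_*$. In the same way,
Lemma~\ref{L:limit}(i) gives the inequalities of (C2) for the remaining $\gamma_i$
and for $\gamma_e^\sigma-v$, whose initial form is $x^\omega$. The point $Z$ lies in
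the polydisc $T_1$. We divide all weights by $n$ and replace $T_1$ by $T_1^n$. By
Lemma~\ref{L:limit}(iii), the standard monomials of the new binomials correspond
bijectively, by weight, to the elements of $\Gamma^{(l-1)}$.

It remains to remove linear binomials. If $e\geq1$ and $n_e=\sigma$, then the
binomial of $s$ is $s-m_e$, and $s$ occurs in no other binomial. We eliminate $s$ as
above; the derivative of the solution again has norm at most~$1$. After renumbering,
suppose that the first binomial is $g_1^{n_1}-g_0$. Then there is a second equation,
because $\Gamma^{(l-1)}\neq\bN$. We solve $E_1=0$ for $g_0$ as a series in $g_1,g_2$
and substitute. This replaces $g_0$ by $g_1^{n_1}$ in the other binomials, and it
does not affect their derivatives in (C1). We renumber and repeat as long as the
first binomial has this form. These eliminations keep the bijection between standard
monomials and $\Gamma^{(l-1)}$.

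The resulting sequence of weights is free. Indeed, let $n_i$ be the exponent of
$g_i$ in its binomial. Then $d_{i-1}/d_i$ divides $n_i$. The standard monomials in
$g_1,\dots,g_i$ have distinct weights modulo $\delta_0$, so
$n_1\cdots n_i\leq\delta_0/d_i$. Hence $n_i=d_{i-1}/d_i$, and the other conditions
hold by construction.

We have obtained a configuration of level $l-1\geq1$, contrary to the choice of~$l$.
\end{proof}

\subsection{Proof of Theorem~\ref{Th:Crit}}
Let $H$ be the plane $f=0$, and let $V\in\bC[a,b]$ be the restriction of $u$ to $H$.
It defines a one-place curve with some semigroup $\Gamma$. The curve $f(c,y,z)=0$ is
isomorphic to $V=c$, and the same holds over $\bC(u)$. By Theorem~\ref{Th:AM}, all
these curves are one-place curves with semigroup $\Gamma$. If $\Gamma=\bN$, then
every $f(c,y,z)$ is a coordinate and has no critical points. So let $\Gamma\neq\bN$.

Take a tower of $f$ as in Theorem~\ref{Th:const} and a tower of $V$. The restriction
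of $g_i$ to $H$ is a combination of the monomials $e_\nu$, $\nu\leq\delta_i$, with
coefficients in $\bC[u]$. The coefficients of the $e_{\delta_i}$ are non-zero and
satisfy the binomials $B_j$. So they are equal to $\rho^{\delta_i}$ for some
$\rho\in\bC(u)$, and $\rho$ must be a polynomial. Rescale the tower of $f$ by
$1/\rho$. Then these coefficients become $1$, and $\beta_i$ becomes a constant
multiple of $\rho^{\delta_{i+1}-w_i}$. Hence
\begin{equation}\label{Eq:beta}
|\beta_i|\leq1\quad\mbox{in }K=\bC((1/u)),\qquad 1\leq i\leq r .
\end{equation}

Suppose that the theorem is false. Then the set $f'_y=f'_z=0$ contains a branch at
infinity along which $u\to\infty$ and $f$ is bounded. A Puiseux parametrization of
this branch gives a critical point of $f$ in the $(y,z)$-plane over $\bar K$, with
$|f|\leq1$. Let $Z$ be its image under $(g_0,\dots,g_r,f)$. Put
$$E_i=P_i-\beta_ig_{i+1},\qquad \gamma_i=g_i|_H,\qquad v=\alpha_Lu,\qquad\psi=0 .$$
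The first $r-1$ equations define the $(y,z)$-plane, and the last one defines $f$ on
it. So $Z$ satisfies (C3) for large $T$. Condition (C2) holds for large $T$, and so
does (C1) by (\ref{Eq:beta}). This is a configuration of level $L$, contrary to
Theorem~\ref{Th:no}.

\subsection{Proof of Theorem~\ref{Th:main}}
The restriction of $u$ to $H$ equals $V^\mu$, where $\mu\geq1$ and $V\in\bC[a,b]$
defines a one-place curve. Let $\Gamma$ be its semigroup.

\medskip
\textbf{Claim 1.} There are $\varphi\in\bC[u,y,z]$, $\xi\in\bC[v]$ and a coordinate
$Q$ of $\bC[u,\tau]$ with the following properties. We have $f=Q(u,\varphi)$ and
\begin{equation}\label{Eq:Q}
Q(v^\mu,\tau)=\mbox{const}\prod_{\zeta^\mu=1}\bigl(\tau-\xi(\zeta v)\bigr).
\end{equation}
The polynomial $\tilde f=\varphi(v^\mu,y,z)-\xi(v)$ defines a plane, on which $v$
restricts to~$V$.

\smallskip
\textit{Proof.} For $\mu=1$ take $\varphi=f$, $\xi=0$ and $Q=\tau$. Let $\mu\geq2$.
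Over $\bC(v)$, where $v^\mu=u$, the curve $f=0$ is the disjoint union of the
one-place curves $V=\zeta v$. Let $f_\zeta$ be their equations in $y,z$. A function
without zeros on a one-place curve is constant. So for any two of these equations,
each divides the other up to adding a constant. Hence each is a polynomial of degree
one in the other.

The polynomials $f_\zeta-f_\zeta(0,0)$ thus span a Galois invariant line over
$\bC(v)$. Choose a generator $\varphi\in\bC[u,y,z]$ of this line which is not
divisible by any $u-c$. Then no $\varphi(c,y,z)$ is constant. So $f=Q(u,\varphi)$
with $Q\in\bC[u,\tau]$ irreducible.

The restriction of $\varphi$ to $H$ is algebraic over $\bC(V)$, so it equals
$\xi(V)$ for a polynomial $\xi$. This gives (\ref{Eq:Q}). The polynomial $\tilde f$
is irreducible and vanishes on the image of the closed embedding
$(V,y,z):H\to\bC^3$. Hence it defines this image.

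Finally, the curve $Q=0$ is parametrized by $(v^\mu,\xi(v))$. It is smooth, because
$(u,\varphi):\bC^3\to\bC^2$ is surjective and $df$ does not vanish on $H$. So it is
a line, and $Q$ is a coordinate by \cite{AM2}. This proves the claim.

\medskip
Write $\bC[u,\tau]=\bC[Q,Q']$ and $\Phi=(u,\varphi)$. Each $\varphi(c,y,z)$ has a
fibre isomorphic to a fibre of $V$. Hence all fibres of $\Phi$, including the
generic ones, are one-place curves with semigroup $\Gamma$.

If $\Gamma=\bN$, then every $\varphi(c,y,z)$ is a coordinate. So $\varphi$ is a
coordinate over $\bC[u]$ by \cite{BD}, and $f=Q(u,\varphi)$ is a coordinate. Assume
from now on that $\Gamma\neq\bN$.

\medskip
\textbf{Claim 2.} For small $\lambda$, the fibre $f=\lambda$ is diffeomorphic to $H$.

\smallskip
\textit{Proof.} By Theorem~\ref{Th:const}, the weights of a tower of $\varphi$ give
a filtration of $\bC[u,y,z]$ whose graded ring is $\bC[u,\varphi][x^\Gamma]$. The
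projective spectrum of its Rees algebra is a proper family $\bar\Phi:X\to\bC^2$
extending $\Phi$, and $X\setminus\bC^3$ is a section. The quotient of two standard
monomials of consecutive weights is a local equation of this section. So $\bar\Phi$
is smooth along it.

Let $\Sigma\subset\bC^2$ be the set of critical values of $\Phi$. Apply
Theorem~\ref{Th:Crit} to $\tilde f$. It shows that on $\Sigma$ every factor of
(\ref{Eq:Q}) tends to infinity as $u\to\infty$. By (\ref{Eq:Q}) the set
$\Sigma\cap\{|Q|\leq1\}$ is therefore bounded. Choose $C$ such that $|Q'|<C-1$ on it.

Consider the proper function $Q\circ\bar\Phi$ on $\bar\Phi^{-1}\{|Q'|\leq C\}$. Near
its zero fibre it is a submersion, and so are its restrictions to the section, to
the boundary, and to their intersection. At points of $H$ this holds because
$df\neq0$. At the other points in question it holds because $\bar\Phi$ is smooth.
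By Ehresmann's theorem, for small $\lambda$ the parts of $\{f=\lambda\}$ and of $H$
on which $|Q'\circ\Phi|<C$ are diffeomorphic.

On each of these two surfaces, $Q'\circ\Phi$ is a locally trivial fibration over the
complement of the disc of radius $C-1$. So each surface is diffeomorphic to the part
just considered. This proves the claim.

\medskip
All but finitely many fibres of $f$ are diffeomorphic to one another. By Claim~2
they are diffeomorphic to $\bC^2$. A smooth affine surface homeomorphic to $\bC^2$
is isomorphic to $\bC^2$, by Ramanujam's theorem \cite{Ram}. A polynomial on $\bC^3$
whose general fibres are isomorphic to $\bC^2$ is a coordinate, by Kaliman's theorem
\cite{Kal}. Hence $f$ is a coordinate.

\section{Relation with known results}
The closest earlier result is the theorem of Russell and Sathaye \cite{RS}. It is
the case $\mu=1$, $\Gamma=\bN$ of Theorem~\ref{Th:main}, in which no critical values
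arise. Other known cases of the conjecture restrict the form of the equation or its
degree. They include linear planes \cite{Sathaye}, planes
$A(u,y)z^n=B(u,y)$ \cite{Wright}, and the families of Ohta \cite{Ohta} and Kishimoto
\cite{Kish}. Kaliman's theorem \cite{Kal}, which we used in the last step, assumes
that the general fibre is a plane. Our contribution is to derive this assumption
from one fibre and one section of it.

In two variables, the critical values at infinity are controlled by a single fibre
through Moh's theorem and through Gwo\'zdziewicz's bound \cite{Gw}. That bound was
refined in \cite{JT} and \cite{ALM}. The proof in \cite{Gw} follows a polar root
through the pseudo-balls of the Kuo--Lu tree. We borrowed this plan for
Theorem~\ref{Th:no}, where a critical point is followed through polydiscs. The new
ingredient is the bound on $\partial E_i/\partial g_{i+1}$ in (C1). It comes from
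the global Theorem~\ref{Th:const} and survives every elimination.

The uniqueness in Lemma~\ref{L:normal} is a variant of the theorem of Abhyankar and
Singh \cite{AS} on embeddings of one-place curves, and normal systems are close to
the canonical forms of Suzuki \cite{Suzuki}. We gave a direct proof because we need
singular curves and systems in which some $\beta_i$ vanish. The study of such curves
as deformations of monomial curves goes back to Pinkham and Teissier.
Lemma~\ref{L:limit} is in the spirit of Ritt's theorems on decompositions of
polynomials.

\end{document}
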